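# Small Index gadgets: the exact disperser threshold, lifting, and a $2^{\Omega(n)}$ monotone circuit lower bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lovett, Meka, Mertz, Pitassi and Zhang conjectured that $N$ copies of the Index gadget of size $m$ map every rectangle of deficiency $\Delta$ onto a set containing a subcube of codimension $O(\Delta)$. Beame and Koroth refuted this for $m\le\log(N/\Delta)-\omega(1)$. We determine the worst-case codimension up to constant factors, and show that the conjectured conclusion holds exactly when $m\ge\log(N/\Delta)-O(1)$. We also reach the two goals that motivated the conjecture. We prove deterministic query-to-communication lifting for all search problems with $m=O(\log^2N)$. Using a gadget of constant size, we prove that an $n$-variable monotone function in P requires monotone circuits of size $2^{\Omega(n)}$.

## 1. Introduction

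Logarithms are binary, and $\mu$ is the uniform probability measure on the ambient set. For $x\in[m]^N$ and $y\in(\{0,1\}^m)^N$, write
$$y[x]=\mathrm{IND}_m^N(x,y)=(y_{1,x_1},\dots,y_{N,x_N}).$$
For sets $X,Y$, the images $Y[x]$ and $Y[X]$ are defined accordingly. Let $\mathrm{cd}(Z)$ be the least codimension of a subcube contained in $Z$, with $\mathrm{cd}(\emptyset)=\infty$. Put
$$\kappa(N,m,\Delta)=\max\{\mathrm{cd}(Y[X]):\ \mu(X),\mu(Y)\ge2^{-\Delta}\}.$$
A distribution of entropy deficiency at most $\Delta$ has support of measure at least $2^{-\Delta}$. So Conjecture 11 of [LMMPZ] says that $\kappa=O(\Delta)$ for all large enough $m$.

A *search problem* $S$ assigns a nonempty set of valid outputs to each $z\in\{0,1\}^N$. This includes total and partial functions. In $S\circ\mathrm{IND}_m^N$, Alice holds $x$, Bob holds $y$, and they must find an output valid for $y[x]$. We write $D$ for decision tree depth and $D^{cc}$ for deterministic communication complexity.

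### Previous results

To my knowledge, the following are the best previous results.

**The conjecture.** It holds once $m$ is near-linear in $N$ [LMMPZ]. The main theorem of Beame and Koroth [BK] is that it fails for $m\le\log(N/\Delta)-\omega(1)$. They prove the same for Inner Product.

**Lifting.** Deterministic lifting was proved for polynomial $m$ in [RM, GPW], and for near-linear $m$ in [LMMPZ]. A variant in [LMMPZ] lets $m$ scale polynomially with the complexity being lifted. Constant-size gadgets are known for other query measures, as in [She, PR], and for restricted protocols [BK]. Lifting with polylogarithmic $m$ is posed as an open problem in [LMMPZ] and [BK].

**Monotone circuits.** The best explicit lower bounds have the form $2^{n^{1/2-o(1)}}$ for a function in NP [CKR], and $2^{n^{1/3-o(1)}}$ for a function in P [dRV]. See [CFMSY] for the status in November 2026. Bounds of $2^{\Omega(n)}$ were known for monotone formulas and span programs [PR], but not for circuits.

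### New results

**Theorem 1 (the exact threshold).** Let $m\ge8$ and $\Delta\ge1$. Put
$$\eta=N2^{-m},\qquad H=\eta+\frac{\Delta}{\log\min\{m,\,2+\Delta/\eta\}}.$$
Then $\kappa=\kappa(N,m,\Delta)$ satisfies
$$\min\{N,\lfloor H/5\rfloor\}\le\kappa\le9H\qquad\text{and}\qquad\lfloor\eta\rfloor\le\kappa\le2\Delta+6\eta.$$
For Inner Product on $b$ bits, the corresponding codimension is at most $2\Delta+24N2^{-b}$.

In particular, $\kappa\le 8\Delta$ whenever $m\ge\log(N/\Delta)$. Both thresholds in [BK] are therefore sharp.

The conjecture is not by itself a lifting theorem, so the next two theorems need separate arguments.

**Theorem 2 (lifting with a polylogarithmic gadget).** For every search problem $S$ on $N$ bits and every $m\ge256\log^2(N+2)$,
$$D^{cc}(S\circ\mathrm{IND}_m^N)\ \ge\ \frac12\,D(S)\log\frac{m}{256\log^2(N+2)}-1.$$

The trivial upper bound is $D(S)(\lceil\log m\rceil+1)$. So for fixed $\delta>0$, large $N$ and $m\ge\log^{2+\delta}N$, the complexity is $\Theta(D(S)\log m)$.

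A *rectangle-dag* for a communication problem (see [GGKS]) is a rooted dag of out-degree at most two, with a rectangle $X_v\times Y_v$ at each node $v$. The root carries all inputs. The rectangle of an internal node is covered by those of its children. Each sink has an output that is valid on its whole rectangle.

A *degree-$d$ pseudoexpectation* for $S$, in the sense of Sherali–Adams, is a linear functional $\tilde{\mathbb E}$ on the functions $\{0,1\}^N\to\mathbb R$ of degree at most $d$ such that:

- $\tilde{\mathbb E}[1]=1$;
- $\tilde{\mathbb E}[1_C]\ge0$ for every subcube $C$ of codimension at most $d$;
- $\tilde{\mathbb E}[1_C]=0$ for every such $C$ on which some single output is valid throughout.

**Theorem 3 (dag-like lifting with a constant gadget).** For every $\varepsilon>0$ there is a constant $m$ with the following property. If $S$ has a pseudoexpectation of degree $d\ge\varepsilon N$, then every rectangle-dag for $S\circ\mathrm{IND}_m^N$ has more than $2^N$ nodes.

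**Corollary 4.** There is a polynomial-time computable family of monotone functions on $n$ variables that requires monotone circuits of size $2^{\Omega(n)}$.

This is optimal up to the constant in the exponent, which in our proof is very small. We do not obtain constant-size lifting for arbitrary decision tree depth or for resolution width.

Sections 2, 3 and 4 are independent of one another.

## 2. Proof of Theorem 1

The upper bounds come from an exponential moment inequality. Its induction is in the style of Talagrand's concentration inequalities [Tal] and of the usual proof of the Sauer–Shelah–Pajor lemma.

Let $g:\mathcal A\times\mathcal B\to\{0,1\}$ be a gadget. For nonempty $F\subseteq\mathcal B$, let $K(F)$ be the set of $j\in\mathcal A$ for which $g(j,\cdot)$ is constant on $F$.

**Lemma 5.** Let $\lambda>1$, $L=2\lambda$ and $\epsilon\ge0$. Suppose that every nonempty $F\subseteq\mathcal B$ satisfies
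$$\mu(F)\le\frac{1-\sigma}{1-\sigma+L\sigma}+\epsilon,\qquad\text{where }\sigma=\mu(K(F)).\tag{1}$$
Then every nonempty $Y\subseteq\mathcal B^N$ satisfies
$$\mathbb E_{x\in\mathcal A^N}\,\lambda^{\mathrm{cd}(g^N(x,Y))}\le\frac{(1+L\epsilon)^N}{\mu(Y)}.$$

*Proof.* We use induction on $N$, the case $N=0$ being trivial. Let $P$ be the projection of $Y$ to the first $N-1$ blocks. For $u\in P$, let $F_u=\{w:(u,w)\in Y\}$. For $j\in\mathcal A$ and $\beta\in\{0,1\}$, put
$$P_j^\beta=\{u\in P:\beta\in g(j,F_u)\},\qquad P_j^*=P_j^0\cap P_j^1.$$

A subcube of $g^{N-1}(x',P_j^*)$ extends to a subcube of $g^N((x',j),Y)$ with its last coordinate free. A subcube of $g^{N-1}(x',P_j^\beta)$ extends with its last coordinate fixed to $\beta$. For each $j$, some $\beta$ has $\mu(P_j^\beta)\ge\mu(P)/2$. The induction hypothesis therefore gives
$$\mathbb E_{x'}\lambda^{\mathrm{cd}(g^N((x',j),Y))}\le(1+L\epsilon)^{N-1}\frac{t_j}{\mu(P)},\qquad t_j=\min\Big\{\frac{\mu(P)}{\mu(P_j^*)},\,L\Big\}.\tag{2}$$

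Let $\bar t$ be the mean of the $t_j$, and let $\alpha$ be the probability distribution on $\mathcal A$ proportional to $t_j$. Since $1\le t_j\le L$, condition (1) gives $\mu(F_u)\le\alpha(\mathcal A\setminus K(F_u))+\epsilon$. Also, $j\notin K(F_u)$ exactly when $u\in P_j^*$. Averaging over $u\in P$,
$$\frac{\mu(Y)}{\mu(P)}\le\epsilon+\sum_j\alpha_j\frac{\mu(P_j^*)}{\mu(P)}\le\epsilon+\sum_j\frac{\alpha_j}{t_j}=\epsilon+\frac1{\bar t}.$$
Hence $\bar t/\mu(P)\le(1+L\epsilon)/\mu(Y)$. Averaging (2) over $j$ completes the induction. ∎

If $\mu(X),\mu(Y)\ge2^{-\Delta}$, the lemma yields a single $x\in X$ with
$$\mathrm{cd}(g^N(x,Y))\le\frac{2\Delta+N\log(1+2\lambda\epsilon)}{\log\lambda}\le\frac{2\Delta+3\lambda\epsilon N}{\log\lambda}.\tag{3}$$

**Upper bound for Index.** Take $2\le\lambda\le m/4$ and $\epsilon=2^{-m}$. If $s=|K(F)|$, then $\mu(F)\le2^{-s}$. This proves (1) when $s=m$. For $s<m$ we have $m\le(s+1)(m-s)$, so
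$$Ls\le(m-s)\frac{s(s+1)}2\le(m-s)(2^s-1).$$
This rearranges to $2^{-s}\le(m-s)/(m-s+Ls)$, which gives (1).

Taking $\lambda=2$ in (3) gives $\kappa\le2\Delta+6\eta$. Next put $B=\min\{m,2+\Delta/\eta\}$ and $\lambda=\max\{2,B/4\}$. Then $\log\lambda\ge\max\{1,\frac13\log B\}$ and $\lambda\eta\le2\eta+\Delta/4$. So (3) gives $\kappa\le6\eta+9\Delta/\log B\le9H$.

**Upper bound for Inner Product.** Take $\lambda=2$ and $\epsilon=4\cdot2^{-b}$. Here $K(F)$ is a subspace, say of dimension $s$. Thus $\mu(F)\le2^{-s}$ and $\sigma=2^{s-b}$.

- If $s=0$, the fraction in (1) is at least $1-4\sigma=1-\epsilon$.
- If $1\le s\le b-3$, it is at least $7/11>\mu(F)$.
- If $s\ge b-2$, then $\mu(F)\le\epsilon$.

So (1) holds, and (3) gives the stated bound.

**Lower bounds.** If every string in $Y[X]$ has at least $r$ ones, then $\mathrm{cd}(Y[X])\ge r$. Following [BK], let $Y^{(r)}$ consist of the $y$ with at least $r$ all-one blocks. We use three examples.

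(a) Take $X=[m]^N$ and $Y=Y^{(\lfloor\eta\rfloor)}$. A binomial variable of mean $\eta$ is at least $\lfloor\eta\rfloor$ with probability at least $1/2$ [KB]. So $\kappa\ge\lfloor\eta\rfloor$.

(b) Let $r=\min\{N,\lfloor\Delta/\log m\rfloor\}$. Fixing $x_i=1$ and $y_{i,1}=1$ for all $i\le r$ shows that $\kappa\ge r$.

(c) Suppose $\Delta\ge4\eta$, and let $r=\min\{N,\lfloor\Delta/(2\log(2+\Delta/\eta))\rfloor\}$. If $r\ge1$, then $r\le\Delta$ gives $r\log(r/\eta)\le\Delta/2$. Therefore
$$\mu(Y^{(r)})\ge\binom Nr2^{-mr}(1-2^{-m})^N\ge(\eta/r)^r4^{-\eta}\ge2^{-\Delta},$$
and $\kappa\ge r$.

If $\Delta<4\eta$, then $H\le5\eta$ and (a) suffices. Otherwise (b) and (c) give $\kappa\ge\min\{N,\lfloor\Delta/(2\log B)\rfloor\}$. One of $\eta$ and $\Delta/(2\log B)$ is at least $H/3$, so together with (a) this proves Theorem 1. ∎

## 3. Proof of Theorem 2

We eliminate the gadgets one at a time from the entire protocol tree. The cost is tracked by a nonlinear version of the series–parallel resistance of an AND–OR tree.

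### 3.1 An inequality for networks

Fix a real number $k\ge1$. For $r_1,\dots,r_p\in(0,\infty]$, put
$$\mathrm{par}(r_1,\dots,r_p)=\Big(\sum_i r_i^{-k}\Big)^{-1/k},$$
with $\infty^{-k}=0$ and $0^{-1/k}=\infty$. This is nondecreasing in each argument, and adding an argument cannot increase it. It is at most $\min_i r_i$. If $p\le2^k$, it is at least $\frac12\min_i r_i$.

A *network* is a finite rooted tree whose internal nodes are *series* or *parallel*. Each series node $v$ has a multiplier $\lambda_v>0$. A set of *active* leaves determines a value at every node:

- an active leaf has value $1$, and any other leaf has value $\infty$;
- a series node has $\lambda_v$ times the sum of its children's values;
- a parallel node has the par of its children's values.

Activating more leaves can only decrease the values.

**Lemma 6.** Let $\Lambda\ge1$, and let $A_0,A_1$ be sets of leaves. Let $a_v,b_v,u_v$ be the values at $v$ for the active sets $A_0$, $A_1$, $A_0\cup A_1$, respectively. Suppose that numbers $q_v\in(0,\infty]$ satisfy the following, where $w$ ranges over the children of $v$:

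1. $q_v\le1$ at each leaf in $A_0\cap A_1$;
2. $q_v\le\lambda_v\sum_wq_w$ at each series node;
3. $q_v\le\min\{\mathrm{par}((q_w)_w),\ \Lambda(a_v+b_v)\}$ at each parallel node.

Then, whenever $a_v$ and $b_v$ are finite,
$$q_v\le u_v+64\Lambda k\,(a_v+b_v-2u_v).$$

*Proof.* Put $K=64\Lambda$ and $s_0=2^{1/k}\le2$. Define
$$\phi(s)=\begin{cases}1-s^{-k},&1\le s\le s_0,\\[2pt] \frac12+\frac k2\,(s/s_0-1),&s\ge s_0.\end{cases}$$
The second piece is tangent to the first at $s_0$. So $\phi$ is concave and nonnegative, and $\phi(s)\le k(s-1)$. Also $\phi(s)\ge s/4$ for $s\ge s_0$.

It suffices to prove, by induction from the leaves, that
$$q_v\le u_v\big(1+K\phi(a_v/u_v)+K\phi(b_v/u_v)\big)\quad\text{whenever }a_v,b_v<\infty.\tag{4}$$
We drop the subscript $v$.

At a leaf, (4) is hypothesis 1. At a series node, every child has finite $a_w$ and $b_w$. Then (4) follows from hypothesis 2 and Jensen's inequality with the weights $\lambda_vu_w/u$.

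At a parallel node, put $\gamma=2-(u/a)^k-(u/b)^k\ge0$.

*Case 1: $\gamma\ge1/8$.* Let $s=\max\{a,b\}/u$, so that $1-s^{-k}\ge1/16$. If $s\le s_0$, then $\phi(s)\ge1/16\ge s/32$. Otherwise $\phi(s)\ge s/4$. In both cases
$$q\le\Lambda(a+b)\le2\Lambda su\le uK\phi(s),$$
which gives (4).

*Case 2: $\gamma<1/8$.* Now $a/u$ and $b/u$ are at most $s_0$, so (4) reads $q\le u(1+K\gamma)$. Children with $u_w=\infty$ also have $a_w=b_w=\infty$, and we omit them from the sums below. For the other children, put
$$\pi_w=(u/u_w)^k,\qquad\gamma_w=2-(u_w/a_w)^k-(u_w/b_w)^k\ge0.$$
By the definition of par, $\sum_w\pi_w=1$ and $\sum_w\pi_w\gamma_w=\gamma$.

Let $T$ be the tangent line at $\gamma$ to the convex function $\psi(g)=(1+Kg)^{-k}$ on $[0,\infty)$. It is decreasing and vanishes at
$$\gamma+\frac{1+K\gamma}{kK}\le2\gamma+\frac1K<\frac12.$$

We claim that $(u_w/q_w)^k\ge T(\gamma_w)$. If $\gamma_w>1/2$, the right side is negative. If $\gamma_w\le1/2$, then $a_w/u_w$ and $b_w/u_w$ are at most $s_0$, so induction gives $(u_w/q_w)^k\ge\psi(\gamma_w)\ge T(\gamma_w)$.

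By hypothesis 3 and the claim,
$$(u/q)^k\ge\sum_w\pi_w(u_w/q_w)^k\ge\sum_w\pi_wT(\gamma_w)=T(\gamma)=(1+K\gamma)^{-k}.$$
This is (4). ∎

### 3.2 The networks of a protocol

Set $k=\log(N+2)$ and $\Lambda=m/(128k^2)\ge2$. Fix a protocol of depth $c$ for $S\circ\mathrm{IND}_m^N$. For a protocol node $v$, let $\mathrm{ht}(v)$ be its height and $v_0,v_1$ its children. Let $X_v$ be the set of $x$ consistent with Alice's bits on the path to $v$. Define $Y_v$ in the same way from Bob's bits.

For $0\le i\le N$ we define a network $\mathcal T_i$. Its main nodes carry labels $(v,\rho)$ with $\rho\in\{0,1,*\}^i$. It is the tree obtained by unfolding the following rules from $(\mathrm{root},*^i)$.

- If $v$ is a leaf, so is $(v,\rho)$.
- If Alice speaks at $v$, then $(v,\rho)$ is a series node with multiplier $1$ and children $(v_0,\rho)$, $(v_1,\rho)$.
- If Bob speaks at $v$, then $(v,\rho)$ is a parallel node. Its children are $(v_0,\rho)$, $(v_1,\rho)$, and one *query node* for each $h\le i$ with $\rho_h=*$. That query node is a series node with multiplier $\Lambda$ and children $(v,\rho^{h\leftarrow0})$, $(v,\rho^{h\leftarrow1})$.

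Given $(x_{\le i},y_{>i})$, declare a leaf $(v,\rho)$ active if, for every $z\in\{0,1\}^i$ consistent with $\rho$, there is $y'\in(\{0,1\}^m)^i$ with
$$y'[x_{\le i}]=z\quad\text{and}\quad(y',y_{>i})\in Y_v.$$
Let $R_i(x_{\le i},y_{>i})$ be the resulting value of the root.

In $\mathcal T_0$, induction on height shows that a node $v$ with $y\in Y_v$ has value at most $2^{\mathrm{ht}(v)}$. Hence
$$R_0(y)\le2^c\quad\text{for all }y.\tag{5}$$

**Lemma 7.** Every $R_i$ is finite everywhere. For all $i\ge1$ and all $x_{<i}$, $y_{>i}$,
$$\mathbb E_{x_i}R_i(x_{\le i},y_{>i})\le\Big(1+\frac1{N+1}\Big)\,\mathbb E_{y_i}R_{i-1}(x_{<i},y_{\ge i}).$$

*Proof.* Assume inductively that $R_{i-1}$ is finite, and fix $x_{<i}$ and $y_{>i}$. For nonempty $B\subseteq\{0,1\}^m$, let $A(B)$ be the set of leaves of $\mathcal T_{i-1}$ that are active for at least one $y_i\in B$. Let $r(B)<\infty$ be the root value for this active set. Let $Q_j$ be the value of $R_i$ when $x_i=j$.

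Suppose $B$ is a subcube in which coordinate $j$ is free. Let $B^0,B^1$ be its halves in which that coordinate is $0$ and $1$. We apply Lemma 6 to $\mathcal T_{i-1}$ with $A_\beta=A(B^\beta)$. For $q$ at $(v,\rho)$, take the value of $(v,\rho*)$ in $\mathcal T_i$ with $x_i=j$. At query nodes, likewise take the value of the corresponding query node.

Hypothesis 1 follows from the definition of activity. Hypothesis 2 holds with equality.

For hypothesis 3, note that the subtree of $\mathcal T_i$ at $(v,\rho\beta)$ is a copy of the subtree of $\mathcal T_{i-1}$ at $(v,\rho)$. In this copy, all leaves from $A_\beta$ are active. So the query node for $h=i$ under $(v,\rho*)$ has value at most $\Lambda(a_{(v,\rho)}+b_{(v,\rho)})$. The other children of $(v,\rho*)$ have the values $q_w$. This gives hypothesis 3.

Put $M=128\Lambda k=m/k>1$. Lemma 6 gives
$$Q_j\le r(B)+M\Big(\frac{r(B^0)+r(B^1)}2-r(B)\Big).\tag{6}$$
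In particular, $Q_j$ is finite.

Choose a uniform point of $\{0,1\}^m$ and an independent uniform ordering $j_1,\dots,j_m$ of $[m]$. Let $B_t$ be the subcube through that point with free coordinates $j_1,\dots,j_t$. Put $r_t=\mathbb E\,r(B_t)$ and $Q=\mathbb E_jQ_j$.

The index $j_t$ is uniform. Given $B_t$ and $j_t$, the subcube $B_{t-1}$ is a uniformly chosen half of $B_t$ along $j_t$. So (6) gives $Q\le r_t+M(r_{t-1}-r_t)$, that is,
$$Q-r_{t-1}\le(1-1/M)(Q-r_t).$$
Iterating over $t=1,\dots,m$,
$$Q-r_0\le(1-1/M)^mQ\le e^{-k}Q\le\frac Q{N+2}.$$
Since $r_0=\mathbb E_{y_i}R_{i-1}$, the lemma follows. ∎

By (5) and Lemma 7, $\mathbb E_xR_N(x)\le e\cdot2^c$. Fix an $x$ with $R_N(x)\le2^{c+2}$.

### 3.3 Extracting a decision tree

We claim that if $x\in X_v$, then the value of $(v,\rho)$ in $\mathcal T_N$ is at least
$$2^{-\mathrm{ht}(v)}(\Lambda/2)^{D(S|_\rho)}.\tag{7}$$
The proof is by induction from the leaves of $\mathcal T_N$.

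An inactive leaf has infinite value. At an active leaf, the subcube $\rho$ lies in $Y_v[x]$. The protocol's output at $v$ is then valid throughout $\rho$, so $D(S|_\rho)=0$ and (7) equals $1$.

At an Alice node, use the child that is consistent with $x$.

At a Bob node, every child has value at least twice (7). For $(v_0,\rho)$ and $(v_1,\rho)$ this holds because the height drops. For a query node, one of the two answers leaves decision tree depth at least $D(S|_\rho)-1$, and the multiplier is $\Lambda$. There are at most $N+2=2^k$ children, so their par is at least (7). This proves the claim.

At the root we obtain $2^{-c}(\Lambda/2)^{D(S)}\le2^{c+2}$. Since $\Lambda/2=m/(256k^2)$, this is Theorem 2. ∎

## 4. Proof of Theorem 3

We split each pointer into an outer and an inner part. Fixing the inner parts at random lets us replace all of Bob's sets by unions of subcubes of small codimension (§4.1). Fixing the outer parts at random then lets us walk down the dag along subcubes of positive pseudoexpectation (§4.2 and §4.3).

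### 4.1 Random projections of an arbitrary set

Random projections of dense sets are also studied in [GRSS, Kor], which prove shattering and light-pattern lemmas. Here we need to allow linear deficiency, a constant sampling rate and exponentially small failure probability at once.

Say that $z$ is *$t$-certified in $Z$* if it lies in a subcube of codimension at most $t$ that is contained in $Z$.

**Lemma 8.** Let $Y\subseteq(\{0,1\}^b)^n$, and let $t\ge0$ be an integer. For independent uniform $x\in[b]^n$ and $y\in(\{0,1\}^b)^n$,
$$\Pr\big[y\in Y\text{ and }y[x]\text{ is not }t\text{-certified in }Y[x]\big]\le3^nb^{-(t+1)/2}.$$

*Proof.* Given $\rho\in\{0,1,*\}^n$ and $x$, define $Y_0=Y$ and sets $Y_i\subseteq(\{0,1\}^b)^{n-i}$ as follows. A suffix $u$ lies in $Y_i$ if, for each bit $\beta$ allowed by $\rho_i$, there is a block $w$ with $w_{x_i}=\beta$ and $(w,u)\in Y_{i-1}$. The set $Y_i$ depends only on $\rho_{\le i}$ and $x_{\le i}$. If $Y_n$ contains the empty string, then unwinding the definition shows that the subcube $\rho$ lies in $Y[x]$.

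Given also $y$, put
$$F_i=\{w:(w,y_{>i})\in Y_{i-1}\}.$$
Let $K_i\subseteq[b]$ be the set of coordinates that are constant on $F_i$. For fixed $\rho$, both $F_i$ and $K_i$ depend only on $(x_{<i},y_{>i})$.

For $y\in Y$, construct $\rho(x,y)$ from left to right. Set $\rho_i=y_{i,x_i}$ if $x_i\in K_i$, and $\rho_i=*$ otherwise. By induction, $y_i\in F_i$ and $y_{>i}\in Y_i$ for every $i$. So the subcube $\rho(x,y)$ contains $y[x]$ and lies in $Y[x]$.

Now fix $\rho$, and let $J$ be its set of fixed coordinates. Define
$$U=\prod_{i\in J}\frac{1[x_i\in K_i]}{\mu(K_i)},\qquad V=\prod_{i\in J}\frac{1[y_i\in F_i]}{\mu(F_i)},$$
with $0/0=0$. For each $y$, averaging over $x_n,\dots,x_1$ in that order gives $\mathbb E_xU\le1$. For each $x$, averaging over $y_1,\dots,y_n$ in that order gives $\mathbb E_yV\le1$.

Suppose that $y\in Y$ and $\rho(x,y)=\rho$. Then all the indicators equal $1$. Since
$$\mu(K_i)\mu(F_i)\le|K_i|\,2^{-|K_i|}/b\le1/b,$$
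we get $UV\ge b^{|J|}$. By Markov's inequality and Cauchy–Schwarz, this event has probability at most
$$b^{-|J|/2}\,\mathbb E\sqrt{UV}\le b^{-|J|/2}.$$
Sum over the at most $3^n$ choices of $\rho$ with $|J|\ge t+1$. ∎

The exceptional $y$ in Lemma 8 depend on $x$. We remove this dependence with the next lemma. The lemma and its proof are those of Lovett, Wu and Zhang [LWZ], with specialized constants.

**Lemma 9.** Let $P_1,P_2,\dots$ be subcubes of a Boolean cube, each of codimension at most $n$. Put $A_i=P_i\setminus\bigcup_{j<i}P_j$. Then $\sum_i\mu(A_i)^{2/3}\le3^n$.

*Proof.* Choose a random subcube $W$ by making each coordinate, independently, free with probability $1/2$ and fixed to each bit with probability $1/4$. Let $p_i=\Pr[W\cap A_i\ne\emptyset]$.

If $W$ meets $A_i$, put $W'=W\cap P_i$. Then $i$ is the first index with $W'\subseteq P_i$. So $(W,i)$ is determined by $W'$ and the set $J$ of newly fixed coordinates. The set $J$ is a subset of the fixed coordinates of $P_i$, and $\Pr[W]=2^{|J|}\Pr[W']$. Summing over $W'$ and $J$ gives $\sum_ip_i\le3^n$.

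The Bonami hypercontractive inequality [OD, Chapter 9] states that $\sum_I2^{-|I|}\hat f(I)^2\le\|f\|_{3/2}^2$. Together with Cauchy–Schwarz, it gives
$$\mu(A_i)^2\le p_i\,\mathbb E_W\big[\mu(A_i\mid W)^2\big]=p_i\sum_I2^{-|I|}\widehat{1_{A_i}}(I)^2\le p_i\,\mu(A_i)^{4/3}.$$
Hence $\mu(A_i)^{2/3}\le p_i$. ∎

**Proposition 10.** Every $Y\subseteq(\{0,1\}^b)^n$ has a subset $E$ with $\mu(E)\le(3/16)^n$ and the following property. For all but a $2^{14n}b^{-(t+1)/2}$ fraction of $x$, *every* point of $(Y\setminus E)[x]$ is $t$-certified in $Y[x]$.

*Proof.* Let $\theta=2^{-12n}$. List all subcubes $P_i$ of codimension at most $n$ with $\mu(Y\cap P_i)\le\theta$, and put $E=Y\cap\bigcup_iP_i$. By Lemma 9,
$$\mu(E)=\sum_i\mu(Y\cap A_i)\le\theta^{1/3}\sum_i\mu(A_i)^{2/3}\le(3/16)^n.$$

Suppose that for some $x$, a point $z\in(Y\setminus E)[x]$ is not $t$-certified in $Y[x]$. The subcube $\{y:y[x]=z\}$ has codimension $n$. It meets $Y\setminus E$, so it is not on the list. For this $x$, the event in Lemma 8 therefore has probability more than $\theta$ over $y$. The fraction of such $x$ is at most $\theta^{-1}3^nb^{-(t+1)/2}\le 2^{14n}b^{-(t+1)/2}$. ∎

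### 4.2 Covers by subcubes

Fix a degree-$d$ pseudoexpectation $\tilde{\mathbb E}$ on $\{0,1\}^N$. Write $\chi_I(z)=(-1)^{\sum_{i\in I}z_i}$ and $\|\hat f\|_1=\sum_I|\hat f(I)|$.

If $f$ has degree at most $d$ and vanishes outside a subcube $C$ of codimension at most $d$, then
$$|\tilde{\mathbb E}f|\le\tilde{\mathbb E}[1_C]\,\|\hat f\|_1.\tag{8}$$
To see this, write $f=\sum_Ic_I1_C\chi_I$, where $I$ ranges over sets of free coordinates of $C$. The functions $1_C\chi_I$ have disjoint Fourier supports and Fourier $\ell_1$-norm $1$. So $\|\hat f\|_1=\sum_I|c_I|$, and $c_I\ne0$ implies $\mathrm{codim}(C)+|I|\le d$. For such $I$, the function $1_C\chi_I$ is a signed sum of indicators of subcubes of codimension at most $d$ that partition $C$. Thus $|\tilde{\mathbb E}[1_C\chi_I]|\le\tilde{\mathbb E}[1_C]$, and (8) follows.

Let $P\subseteq(\{0,1\}^a)^N$ be a subcube of codimension at most $d$, and let $\xi\in[a]^N$. Then $P[\xi]$ is a subcube of no larger codimension. Call $P$ *live for $\xi$* if $\tilde{\mathbb E}[1_{P[\xi]}]>0$.

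The next lemma uses the Fourier decay behind the pattern matrix method [She].

**Lemma 11.** Let $s,t\ge0$ be integers with $2t+s\le d$. Let $P,Q_1,\dots,Q_L$ be subcubes of $(\{0,1\}^a)^N$ of codimension at most $t$, with $P\subseteq\bigcup_jQ_j$. Then
$$\Pr_\xi[P\text{ is live and no }Q_j\text{ is live}]\le L\,2^{N/2}a^{-s/2}.$$

*Proof.* Discard any $Q_j$ disjoint from $P$. Assigning each point of $P$ to the first $Q_j$ that contains it gives
$$1_P=\sum_j1_{P\cap Q_j}\,g_j,\tag{9}$$
where $g_j$ is $\{0,1\}$-valued and depends only on the free coordinates of $P\cap Q_j$.

Define $M_\xi g(z)=\mathbb E[g(y)\mid y[\xi]=z]$ for uniform $y$. This operator is multiplicative on functions of disjoint sets of coordinates. For a subcube $Q$, we have $M_\xi1_Q=2^{-r}1_{Q[\xi]}$, where $r$ counts the fixed coordinates of $Q$ that are not of the form $(i,\xi_i)$. Applying $M_\xi$ to (9) and rescaling gives
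$$1_{P[\xi]}=\sum_j\omega_j1_{C_j}M_\xi g_j,\qquad C_j=(P\cap Q_j)[\xi],\quad0<\omega_j\le1.$$

Split $M_\xi g_j=\ell_j+e_j$ into its Fourier parts of degree at most $s$ and more than $s$. The coefficient of $\chi_I$ in $M_\xi g_j$ is $\hat g_j(\{(i,\xi_i):i\in I\})$. A fixed set of more than $s$ coordinates has this form with probability at most $a^{-s}$. By Parseval,
$$\mathbb E_\xi\|e_j\|_2^2\le a^{-s}.\tag{10}$$

Consider
$$f=1_{P[\xi]}-\sum_j\omega_j1_{C_j}\ell_j=\sum_j\omega_j1_{C_j}e_j.$$
This function has degree at most $2t+s\le d$ and vanishes outside $P[\xi]$.

Suppose that $P$ is live and no $Q_j$ is. Applying (8) with $C=Q_j[\xi]$ gives $\tilde{\mathbb E}[1_{C_j}\ell_j]=0$. Hence $\tilde{\mathbb E}f=\tilde{\mathbb E}[1_{P[\xi]}]>0$. Applying (8) with $C=P[\xi]$ now gives
$$1\le\|\hat f\|_1\le2^{N/2}\|f\|_2\le2^{N/2}\sum_j\|e_j\|_2.$$
By (10), the right side has expectation at most $L2^{N/2}a^{-s/2}$. Markov's inequality finishes the proof. ∎

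### 4.3 The lower bound

Set
$$a=2^{\lceil50/\varepsilon\rceil},\qquad b=2^{\lceil300a/\varepsilon\rceil},\qquad m=ab,$$
$$n=aN,\qquad t=\lfloor d/10\rfloor,\qquad s=d-2t.$$
Identify $[m]$ with $[a]\times[b]$. Bob's input then consists of $n$ blocks of $b$ bits, indexed by $[N]\times[a]$. For $x\in[b]^{[N]\times[a]}$ and $\xi\in[a]^N$, let $\xi\star x\in[m]^N$ have $i$-th entry $(\xi_i,x_{i,\xi_i})$. Then
$$y[\xi\star x]=(y[x])[\xi].$$

Suppose that a rectangle-dag for $S\circ\mathrm{IND}_m^N$ has at most $2^N$ nodes.

**Step 1: remove the exceptional sets.** As in [GGKS], order the nodes so that children precede parents. In this order, put
$$Y'_v=Y_v\setminus\bigcup_{u<v}E_u,$$
and let $E_v\subseteq Y'_v$ be the set that Proposition 10 gives for $Y'_v$. The sets $E_v$ have total measure at most $2^N(3/16)^n<2^{-n}$.

**Step 2: fix the inner pointers.** Since $t+1>\varepsilon N/10$,
$$2^N\,2^{14n}\,b^{-(t+1)/2}<2^{15aN}b^{-\varepsilon N/20}\le1.$$
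So we can fix an $x$ for which the conclusion of Proposition 10 holds at every node. Let $\mathcal P_v$ be the family of subcubes of codimension at most $t$ contained in $Y'_v[x]\subseteq\{0,1\}^n$. These families have two properties.

(i) The whole cube belongs to $\mathcal P_{\rm root}$. Indeed, each fibre of $y\mapsto y[x]$ has measure $2^{-n}$, so Step 1 cannot remove all of it.

(ii) If $U$ is a set of children of $v$ with $Y_v\subseteq\bigcup_{u\in U}Y_u$, then every $P\in\mathcal P_v$ is covered by the members of $\bigcup_{u\in U}\mathcal P_u$. Indeed, each $y\in Y'_v$ lies in $Y'_u\setminus E_u$ for some $u\in U$, so $y[x]$ is $t$-certified in $Y'_u[x]$.

**Step 3: fix the outer pointers.** The number of subcubes of $\{0,1\}^n$ of codimension at most $t$ is
$$L=\sum_{i\le t}\binom{aN}i2^i\le a^t(1+2/a)^{aN}\le a^t2^{3N}.$$
Apply Lemma 11 to each triple $(v,U,P)$ as in (ii). The set $U$ must be nonempty, so there are at most $3\cdot2^NL$ triples. The probability that some bad event occurs is at most
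$$3\cdot2^NL^2\,2^{N/2}a^{-s/2}<2^{10N}a^{3t-d/2}\le2^{10N}a^{-\varepsilon N/5}\le1.$$
Fix a $\xi$ for which none occurs.

**Step 4: walk to a sink.** We maintain a node $v$ with $\xi\star x\in X_v$ and a live subcube $P\in\mathcal P_v$. By (i), we can start at the root.

At an internal node $v$, let $U$ be the set of children $u$ with $\xi\star x\in X_u$. The children's rectangles cover $\{\xi\star x\}\times Y_v$, so $Y_v\subseteq\bigcup_{u\in U}Y_u$. By Step 3, some $u\in U$ has a live member of $\mathcal P_u$. Move to it.

Eventually we reach a sink $v$. Its output is valid on all of $P[\xi]\subseteq Y_v[\xi\star x]$. Hence $\tilde{\mathbb E}[1_{P[\xi]}]=0$, although $P$ is live. This contradiction proves Theorem 3. ∎

## 5. Proof of Corollary 4

Take an explicit family of $r$-regular expander graphs $(V,E)$ [HLW]. Thus there are constants $r$ and $h>0$ such that the edge boundary satisfies $|\partial U|\ge h|U|$ whenever $|U|\le|V|/2$. Assume $|V|$ is large, and let $N=|E|$.

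Choose charges $\sigma_v\in\mathbb F_2$ with sum $1$. The Tseitin equations
$$\sum_{e\ni v}z_e=\sigma_v\qquad(v\in V)$$
are inconsistent. Let $S$ be the problem of finding a vertex whose equation is violated.

**The pseudoexpectation.** We recall the standard construction [Gri]. Let $d$ be the largest integer below $h|V|/4$, so that $d=\Omega(N)$. Call $U\subseteq V$ *small* if $|U|<|V|/4$. By expansion, distinct small sets have distinct boundaries. Put $\sigma(U)=\sum_{v\in U}\sigma_v$. For $|I|\le d$, define
$$\tilde{\mathbb E}\chi_I=\begin{cases}(-1)^{\sigma(U)}&\text{if }I=\partial U\text{ for a small }U,\\0&\text{otherwise.}\end{cases}$$

Fix $J\subseteq E$ with $|J|\le d$. The small sets with boundary in $J$ are closed under symmetric difference. Indeed, such a difference has size below $|V|/2$ and boundary in $J$, so its size is at most $d/h<|V|/4$.

The equations $\sum_{e\in\partial U}z_e=\sigma(U)$ for these sets are therefore consistent. On functions of $z_J$, the functional $\tilde{\mathbb E}$ is the average over their solutions. This gives normalization and nonnegativity.

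If a subcube with fixed set $J$ violates the equation at $v$ throughout, then $\partial\{v\}\subseteq J$. That equation is then among those above, so the subcube has pseudoexpectation zero. Hence Theorem 3 applies to $S$ with some constant $m$.

**The function.** We use the usual translation of a lifted search problem into a monotone function [RM, GGKS]. There is one input bit for each pair $(v,j)$ with $v\in V$ and $j\in[m]^{\partial\{v\}}$. This gives $n=m^r|V|=\Theta(N)$ inputs. The bit $(v,j)$ selects the equation
$$\sum_{e\ni v}y_{e,j_e}=\sigma_v$$
over $\mathbb F_2$. Let $F$ equal $1$ exactly when the selected equations are inconsistent. Then $F$ is monotone, and Gaussian elimination computes it in polynomial time.

For $x\in[m]^E$, let $\alpha^x$ select the pairs $(v,x|_{\partial\{v\}})$. Their equations sum to $0=1$, so $F(\alpha^x)=1$. For $y\in(\{0,1\}^m)^E$, let $\beta^y$ select all equations that $y$ satisfies, so $F(\beta^y)=0$.

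Given a monotone circuit of fan-in two for $F$, assign to each node $g$ the rectangle
$$\{x:g(\alpha^x)=1\}\times\{y:g(\beta^y)=0\}.$$
The output node carries all pairs. The rectangle of an AND or OR gate is covered by those of its inputs. At the input node $(v,j)$, every pair in the rectangle has $y[x]$ violating the equation at $v$.

This is a rectangle-dag for $S\circ\mathrm{IND}_m^N$. By Theorem 3, the circuit has more than $2^N=2^{\Omega(n)}$ nodes. ∎

## References

- [BK] P. Beame, S. Koroth. On disperser/lifting properties of the Index and Inner-Product functions. ITCS 2023; arXiv:2211.17211.
- [CFMSY] B. Cavalar, T. B. Fabris, P. Mukhopadhyay, S. Srinivasan, A. Yehudayoff. Derandomized sunflowers and radical lower bounds. arXiv:2611.23109.
- [CKR] B. Cavalar, M. Kumar, B. Rossman. Monotone circuit lower bounds from robust sunflowers. Algorithmica, 2022.
- [dRV] S. F. de Rezende, M. Vinyals. Lifting with colourful sunflowers. CCC 2025.
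- [GGKS] A. Garg, M. Göös, P. Kamath, D. Sokolov. Monotone circuit lower bounds from resolution. STOC 2018.
- [GPW] M. Göös, T. Pitassi, T. Watson. Deterministic communication vs. partition number. SIAM J. Comput., 2018.
- [Gri] D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. Theoret. Comput. Sci., 2001.
- [GRSS] M. Göös, A. Riazanov, A. Sofronova, D. Sokolov. Top-down lower bounds for depth-four circuits. FOCS 2023.
- [HLW] S. Hoory, N. Linial, A. Wigderson. Expander graphs and their applications. Bull. AMS, 2006.
- [KB] R. Kaas, J. M. Buhrman. Mean, median and mode in binomial distributions. Statistica Neerlandica, 1980.
- [Kor] O. Korten. Top-down lower bounds for all depths. arXiv:2609.38677.
- [LMMPZ] S. Lovett, R. Meka, I. Mertz, T. Pitassi, J. Zhang. Lifting with sunflowers. ITCS 2022.
- [LWZ] S. Lovett, K. Wu, J. Zhang. Decision list compression by mild random restrictions. STOC 2020; arXiv:1909.10658.
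- [OD] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [PR] T. Pitassi, R. Robere. Strongly exponential lower bounds for monotone computation. STOC 2017.
- [RM] R. Raz, P. McKenzie. Separation of the monotone NC hierarchy. Combinatorica, 1999.
- [She] A. Sherstov. The pattern matrix method. SIAM J. Comput., 2011.
- [Tal] M. Talagrand. Concentration of measure and isoperimetric inequalities in product spaces. Publ. Math. IHÉS, 1995.
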